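\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\title[Miyaoka--Yau inequality and uniformization of klt pairs]{The Miyaoka--Yau inequality and uniformization for klt pairs with arbitrary rational coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hX}{\widehat{X}}
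\newcommand{\hS}{\widehat{S}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\Ric}{\mathrm{Ric}\,}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\MY}{\mathrm{MY}}
\newcommand{\bK}{\mathbf{K}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
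Let $(X,\Delta)$ be a projective pair whose boundary has arbitrary rational coefficients, and define $c_2(X,\Delta)$ by the normalized volumes of its singularities in codimension two. We prove the Miyaoka--Yau inequality for minimal log canonical pairs and for K-semistable log Fano pairs. For a K\"ahler--Einstein klt pair, equality holds if and only if the metric has constant holomorphic sectional curvature, and the metric is then conical at every point of $X$. We also prove that Langer's local orbifold Euler number of a log canonical surface pair is a quarter of its normalized volume.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a projective manifold of dimension $n\geq2$ and let $L$ be an ample $\Q$-divisor. A K\"ahler--Einstein metric on $X$ imposes an inequality between Chern numbers, and this inequality detects complex space forms.

\begin{theo}\textup{\cite{CO75,Yau77}}\label{classical}
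If $\omega\in c_1(L)$ is K\"ahler--Einstein, then
$$\left(2(n+1)c_2(X)-nc_1(X)^2\right)\cdot L^{n-2}\geq0,$$
with equality if and only if $\omega$ has constant holomorphic sectional curvature.
\end{theo}

For pairs $(X,\Delta)$, the following is known.
\begin{itemize}
\item If the pair is klt and has standard coefficients $1-\frac1m$, it is an orbifold in codimension two. Theorem~\ref{classical} holds with orbifold Chern classes, and equality characterizes quotients of the ball, of $\C^n$ and of $\PP^n$ \cite{GKPT19,GT22,GKP22,CGG24,DGP24}. The log Fano case was completed by Dailly \cite{Dai25,Dai26}. Further inequalities for varieties are proved in \cite{HI26,Mul26}.
\item For arbitrary coefficients, the inequality is known for log smooth pairs \cite{GT22,Li21}. Langer proved it for log canonical surfaces of non-negative Kodaira dimension, in terms of local Euler numbers defined by an asymptotic Riemann--Roch formula \cite{Lan03}.
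\item For Calabi--Yau weighted hyperplane arrangements in $\PP^n$, the inequality and its equality case are due to Panov when $n=2$ \cite{Pan09} and to de Borbon and Panov in general \cite{dBP24,dBP25}.
\end{itemize}

Standard coefficients leave out most known singular space forms. The cone manifolds of Deligne--Mostow, Thurston and Couwenberg--Heckman--Looijenga \cite{DM86,Thu98,CHL05} come in families with varying angles, and in general they are neither orbifolds nor log smooth. Langer expected that equality in his inequality means constant curvature \cite[Introduction]{Lan03}. De Borbon and Spotti proposed an inequality for conical K\"ahler--Einstein metrics in any dimension, with the same equality case \cite{dBS18}. The absence of such a theorem for general klt pairs is pointed out in \cite[App.~C]{dBP24}. The purpose of this paper is to prove it.

Let $(X,\Delta)$ be a log canonical (lc) pair and let $Z\subset X$ be a subvariety of codimension two. We denote by $\hvol(Z)$ the normalized volume of a general surface section of the pair at one of its points on $Z$. It is zero by convention when this point is not klt. Choose a constructible function on $X$ whose value at the general point of every such $Z$ is $\frac14\hvol(Z)$. We define
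$$c_2(X,\Delta)\in H_{2n-4}(X,\Q)$$
as the component of degree $2n-4$ of its Chern--Schwartz--MacPherson class; an explicit formula is given in \eqref{c2}. For a klt pair with standard coefficients, $\frac14\hvol(Z)$ is the inverse of the order of the isotropy group, which is the usual orbifold weight. We set $c_1(X,\Delta):=-c_1(K_X+\Delta)$ and
$$\MY_L(X,\Delta):=\left(2(n+1)c_2(X,\Delta)-nc_1(X,\Delta)^2\right)\cdot L^{n-2}.$$

\begin{theoA}
Let $(X,\Delta)$ be a projective pair of dimension $n\geq2$, where $\Delta$ is an effective $\Q$-divisor. Then $\MY_L(X,\Delta)\geq0$ in each of the following cases:
\begin{itemize}
\item $(X,\Delta)$ is lc and $L=K_X+\Delta$ is nef;
\item $(X,\Delta)$ is lc, $K_X+\Delta\equiv0$ and $L$ is ample;
\item $(X,\Delta)$ is a K-semistable log Fano pair and $L=-(K_X+\Delta)$.
\end{itemize}
\end{theoA}

Assume now that the pair is klt and that $c_1(X,\Delta)=\lambda c_1(L)$, with $L$ ample and $\lambda\in\{-1,0,1\}$. A singular K\"ahler--Einstein metric $\omega\in c_1(L)$ exists if $\lambda\leq0$ \cite{EGZ09}, and if $\lambda=1$ and the pair is K-polystable \cite{LXZ22}. Put
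$$X^\circ:=X_{\mathrm{reg}}\setminus|\Delta|,\qquad \kappa:=\frac{\lambda}{n+1},\qquad \Phi_\kappa(s):=\frac1\kappa\log(1+\kappa s),\qquad\Phi_0(s):=s.$$

\begin{theoB}
Let $(X,\Delta=\sum a_i\Delta_i)$ be a projective klt pair of dimension $n\geq2$ with a singular K\"ahler--Einstein metric $\omega\in c_1(L)$. The following are equivalent:
\begin{itemize}
\item[$(i)$] $\MY_L(X,\Delta)=0$;
\item[$(ii)$] $\omega$ has constant holomorphic sectional curvature on $X^\circ$.
\end{itemize}
When they hold, the metric has the following structure.
\begin{itemize}
\item[$(a)$] The inclusion $X^\circ\subset X$ extends to a homeomorphism from the metric completion of $(X^\circ,\omega)$ onto $X$.
\item[$(b)$] Near every point $x\in X$ we have $\omega=\ddc\Phi_\kappa(r^2)$, where $r$ is continuous and $\ddc r^2$ is a flat K\"ahler cone metric with apex $x$ and radius $r$. The Euler vector field of the cone extends holomorphically across $X\setminus X^\circ$, and the germ $(X,\Delta,x)$ is quasi-homogeneous.
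\item[$(c)$] At a general point of $\Delta_i$, there are holomorphic coordinates in which $r^2=|z_1|^{2(1-a_i)}+|z_2|^2+\dots+|z_n|^2$.
\end{itemize}
\end{theoB}

The construction behind these two theorems also computes Langer's local Euler numbers. The following statement was conjectured by de Borbon, Spotti and Li, and its non-klt part by Langer; see \cite{dBS17}, \cite[Conj.~1.5]{Li21} and \cite[Conj.~6.21]{LLX20}. Li proved it for log Fano and log Calabi--Yau cones \cite{Li21}.

\begin{theoC}
Let $x$ be a point of an algebraic lc surface pair $(S,D)$. Then
$$e_{\mathrm{orb}}(x;S,D)=\begin{cases}\frac14\hvol(x;S,D)&\text{if $(S,D)$ is klt at $x$,}\\ 0&\text{otherwise.}\end{cases}$$
\end{theoC}

Coefficients are rational throughout, whereas \cite{Pan09,dBP24,dBP25} allow real weights. We do not study the equality case for pairs that are not klt, or for strictly K-semistable pairs.

\medskip
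\emph{Strategy of the proof}\\
The inequality is the Bogomolov--Gieseker inequality for a bundle of rank $n+1$ on an adapted cover. This bundle is Tian's canonical extension \cite{Tia92} in the Fano case and Simpson's Higgs bundle \cite{Sim88} in the canonically polarized case, as in \cite{GKPT19,GT22,Dai26}. For non-standard coefficients the cover need not be lc, even in codimension two. The difficulty is to extend the bundle to a resolution without loss in the inequality.

In Section~\ref{sec:model} we construct, over a general surface, an extension that is semistable of degree zero on every exceptional curve. Along the curve that minimizes the normalized volume, this is the K-semistability of a marked sphere. That link was found by Li for cones \cite{Li21}, and the twist we use along this curve generalizes the parabolic weight chosen by Panov for line arrangements \cite{Pan09}. The new step is an elementary modification along all the other exceptional curves, which does not change $c_2$. Theorems A and C follow.

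In the equality case, we obtain flat metrics over general surfaces and glue them along curves. A Liouville theorem shows that the resulting metric has the same curvature as the one induced by $\omega$. The cone structure comes from a normal form for the developing map on a log resolution. Finally, this structure and the semistability on exceptional curves give the implication $(ii)\Rightarrow(i)$.

\section{Setup}

A pair $(X,\Delta)$ consists of a normal complex projective variety and a $\Q$-divisor $\Delta=\sum a_i\Delta_i$ with $0<a_i\leq1$, such that $K_X+\Delta$ is $\Q$-Cartier. All pairs are lc. For a log resolution $\pi:\hX\to X$, we write $\hD$ for the strict transform of $\Delta$ and $E=\sum E_j$ for the exceptional locus, which we assume to be a divisor supporting a $\pi$-ample divisor. We set
$$B:=\hD+E=\sum b_iB_i.$$
We write $\ddc=\mathbf{i}\partial\overline\partial$ and omit the factors $2\pi$ in Chern forms. Pullbacks of functions and forms are often left implicit.

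\subsection{Normalized volumes in codimension two}

The normalized volume of a klt surface germ $(S,D,x)$ is
$$\hvol(x;S,D)=\inf_G A_{S,D}(G)^2\,\vol(\ord_G),$$
where $G$ runs over the prime divisors over $x$ and $A_{S,D}$ is the log discrepancy. We use the following result of Li and Xu.

\begin{theo}\textup{\cite{LX18,LX20}, see \cite[Thm.~4.15]{LLX20}}\label{LiXu}
The infimum is attained by a unique divisor $G_x$. There is a projective birational morphism $\mu:S'\to S$ with exceptional locus $G_x\simeq\PP^1$ such that $(S',\mu_*^{-1}D+G_x)$ is plt. If $\mathrm{Diff}=\sum\delta_p\,p$ is the different on $G_x$, then $(G_x,\mathrm{Diff})$ is a K-semistable log Fano pair, that is,
\begin{equation}\label{Troyanov}
\delta:=\sum_p\delta_p<2\qquad\text{and}\qquad 0\leq\delta_p\leq\delta/2\quad\text{for all }p.
\end{equation}
\end{theo}

With $A_x:=A_{S,D}(G_x)$, we have $\hvol(x;S,D)=-A_x^2\,G_x^2$.

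Let $\pi:\hS\to S$ be a log resolution that is not an isomorphism over $x$. The exceptional curves over $x$ are rational. The \emph{weighted graph} at $x$ is the dual graph of $B$ near $\pi^{-1}(x)$, together with the self-intersections of the exceptional curves and the coefficients of the other branches.

\begin{lemm}\label{graph}
The divisor $G_x$ is reached from $\hS$ by blowing up only nodes of the reduced total transform of $B$. This sequence of blow-ups, $A_x$ and $\hvol(x;S,D)$ depend only on the weighted graph.
\end{lemm}

\begin{proof}
A divisor $G$ over $x$ is reached by blowing up its successive centers. Each center is a node or a free point, that is, a point lying on only one component. The final weighted graph depends only on the initial one and on the components containing each center. It determines $A_{S,D}(G)$ by adjunction. It also determines $\vol(\ord_G)=-1/(I^{-1})_{GG}$, where $I$ is the intersection matrix of the exceptional curves. If a free point occurred for $G_x$, moving it along its curve would produce a second minimizer.
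\end{proof}

Let $L$ be an ample $\Q$-divisor on $X$. By a \emph{general surface} we mean the intersection $S$ of general members of $n-2$ very ample systems $|m_iL|$. By Bertini's theorem, $(S,D:=\Delta_{|S})$ is lc, the surface $\hS:=\pi^{-1}(S)$ is transverse to the strata of $B$, and $\hS\to S$ is a log resolution. The finite set $S\cap\pi(E)$ consists of $(\prod m_i)\,L^{n-2}\cdot Z$ general points of each codimension two component $Z$ of $\pi(E)$.

The weighted graph at such a point is determined by the general fiber of $\pi$ over $Z$, because a component $C$ of $E_j\cap\hS$ has self-intersection $E_j\cdot C$. Hence $\hvol(Z)$ is well defined. Moreover, after finitely many blow-ups of codimension two strata of $B$, the following condition holds for all general surfaces:
\begin{equation}\label{extract}
G_x\text{ is a curve on }\hS\text{ for every klt point }x\in S\cap\pi(E).
\end{equation}

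\subsection{The second Chern class and adapted bundles}

Let $c_*$ be MacPherson's transformation from constructible functions to homology \cite{Mac74}. It commutes with proper direct images, and $c_*(\mathbf 1_V)=c(T_V)\cap[V]$ for $V$ smooth. Applying this to the strata of $B$, we get
$$c_*\Big(\prod_i(1-b_i\mathbf 1_{B_i})\Big)=c(\hX,B):=c(T_{\hX})\prod_i\frac{1+(1-b_i)B_i}{1+B_i}.$$
The direct image of $\prod(1-b_i\mathbf 1_{B_i})$ vanishes on $\pi(E)$. Two transverse branches with coefficients $a,b$ on a smooth surface have normalized volume $4(1-a)(1-b)$. Therefore the function
$$\pi_*\prod_i(1-b_i\mathbf 1_{B_i})+\frac14\sum_{Z\subset\pi(E)}\hvol(Z)\mathbf 1_Z$$
has the generic values required in the introduction. Two such functions differ only in codimension at least three. So $c_2(X,\Delta)$ is well defined, and for every log resolution
\begin{equation}\label{c2}
c_2(X,\Delta)=\pi_*c_2(\hX,B)+\frac14\sum_{Z\subset\pi(E)}\hvol(Z)\,[Z].
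\end{equation}

\begin{nota}\label{notation}
We fix a log resolution $\pi$ that is an isomorphism over $X^\circ$ and satisfies \eqref{extract}. Let $f:Y\to\hX$ be a Kawamata cover \cite[Prop.~4.1.12]{Laz04}. Thus $f$ is finite, $Y$ is smooth, $f^*B_i=NB_i'$, and $B':=\sum B_i'$ has simple normal crossings. The integer $N$ is sufficiently divisible, as specified in the proof of Proposition~\ref{model}. We set
$$g:=\pi\circ f,\qquad F:=f^{-1}(E),\qquad H:=g^*L.$$
We denote by $Y^\circ\subset g^{-1}(X^\circ)$ the locus where $f$ is \'etale, and by $\nu:Y\to\overline Y$ the birational part of the Stein factorization of $g$.
\end{nota}

Let $(z_i)$ be local coordinates on $\hX$ in which $B=\sum b_i\{z_i=0\}$, where we allow $b_i=0$. The \emph{adapted cotangent bundle} $\Omega_f(B)$ is the vector bundle on $Y$ with local frame $(z_i^{-b_i}\mathrm dz_i)_i$. The \emph{adapted tangent bundle} is $\cT:=\Omega_f(B)^\vee$. Residues give an exact sequence
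$$0\to f^*\Omega^1_{\hX}\to\Omega_f(B)\to\bigoplus_i\cO_Y\big((b_i-1)f^*B_i\big)/\cO_Y(-f^*B_i)\to0,$$
so that $c(\cT)=f^*c(\hX,B)$. There is a natural map $\Omega_f(B)\to\Omega^1_Y(\log B')$, whose image has no pole along $B_i'$ when $b_i<1$.

\subsection{Singular K\"ahler--Einstein metrics}

Assume that $(X,\Delta)$ is klt and that $c_1(X,\Delta)=\lambda c_1(L)$. Let $\omega_X\in c_1(L)$ be a multiple of a Fubini--Study form. Let $\sigma_j$ and $s_i$ be sections defining $E_j$ and $\hD_i$, with smooth norms at most $1$, and put $|\sigma|:=\prod|\sigma_j|$.

A singular K\"ahler--Einstein metric \cite{EGZ09,BBEGZ19} is a positive current $\omega=\omega_X+\ddc\varphi$, with $\varphi$ bounded, which is a smooth K\"ahler metric with $\Ric\omega=\lambda\omega$ on $X^\circ$ and satisfies on $\hX$
\begin{equation}\label{MA}
\omega^n=e^{-\lambda\varphi}\prod_j|\sigma_j|^{2e_j}\prod_i|s_i|^{-2a_i}\,\mathrm dV.
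\end{equation}
Here the $e_j>-1$ are the discrepancies and $\mathrm dV$ is a smooth volume form.

For suitable norms and $\varepsilon_j>0$, the form $\omega_X+\ddc\sum\varepsilon_j\log|\sigma_j|^2$ extends from $\hX\setminus E$ to a K\"ahler form $\widehat\omega$ on $\hX$. For small $\varepsilon>0$, set
$$\chi:=\sum_j\varepsilon_j\log|\sigma_j|^2+\varepsilon\sum_i|s_i|^{2(1-a_i)},\qquad\omega_c:=\omega_X+\ddc\chi\quad\text{on }X^\circ.$$
Then $\omega_c$ is a cone metric for $(\hX,\hD)$. In other words, it is quasi-isometric to any smooth metric on $\Omega_f(\hD)^\vee$.

The first estimate below is a quantitative form of \cite[Thm.~6.2]{GP16}. We include a proof since we need the polynomial dependence on $|\sigma|$.

\begin{lemm}\label{estimate}
There are $C,l>0$ such that, on $X^\circ$,
$$C^{-1}|\sigma|^l\omega_c\leq\omega\leq C|\sigma|^{-l}\omega_c\qquad\text{and}\qquad|\partial\varphi|_{\omega_c}\leq C|\sigma|^{-l}.$$
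\end{lemm}

\begin{proof}
Write the right-hand side of \eqref{MA} as $e^{\psi^+-\psi^-}\prod|s_i|^{-2a_i}\mathrm dV$, where the quasi-psh functions $\psi^\pm$ collect the terms of each sign. Take smooth functions $\psi^\pm_t$ decreasing to $\psi^\pm$ as $t\to0$, with $\ddc\psi_t^\pm\geq-C\widehat\omega$. Solve
$$\omega_t^n=c_te^{\psi_t^+-\psi_t^-}\prod|s_i|^{-2a_i}\mathrm dV,\qquad\omega_t=\omega_X+t\widehat\omega+\ddc\varphi_t,\qquad\sup\varphi_t=0,$$
where $c_t$ is a normalizing constant. The densities are bounded in $L^p$ for some $p>1$. Hence the $\varphi_t$ are uniformly bounded and $\omega_t\to\omega$ weakly \cite{EGZ09,GZ12}. For fixed $t$, the metric $\omega_t$ is smooth off $\hD$ and quasi-isometric to $\omega_c$ \cite[Thm.~A]{GP16}.

Choose a hermitian ample line bundle $A$ on $\hX$ and sections $\eta_k$ generating $\Omega_f(\hD)\otimes f^*A$. The function $T_t:=\sum|\eta_k|^2_{\omega_t}$ is comparable to $\tr_{\omega_t}\omega_c$, uniformly in $t$. We have $\Ric\omega_t\geq-(\ddc\psi_t^++C\widehat\omega)$, and the form in parentheses is semipositive. Bochner's formula then gives, on $Y^\circ$,
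$$\tr_{\omega_t}\ddc(\log T_t+\psi_t^+)\geq-C\,\tr_{\omega_t}\omega_c.$$
So for a large constant $M$ independent of $t$, the function $\Psi_t:=\log T_t+\psi_t^++M(\chi-\varphi_t)$ satisfies $\tr_{\omega_t}\ddc\Psi_t\geq\tr_{\omega_t}\omega_c-Mn$. It is bounded above for each $t$.

Add to $\Psi_t$ a small multiple of a negative $\widehat\omega$-psh function with logarithmic poles along $B$ and the branch locus of $f$. The sum has a maximum in $Y^\circ$, where $\tr_{\omega_t}\omega_c\leq2Mn$. Letting the multiple tend to zero, we get $\Psi_t\leq C$ uniformly. Thus $\omega_t\geq C^{-1}e^{\psi^++M\chi}\omega_c$, and the lower bound follows as $t\to0$. Together with \eqref{MA}, it implies the upper bound.

For the gradient at a point $z$, restrict $\varphi$ to the disc centered at $z$ in the $i$-th coordinate direction, with radius a small multiple of $|\sigma(z)|$. Let $a\in[0,1)$ be the coefficient of $\{z_i=0\}$ in $\hD$. The restriction is bounded and quasi-subharmonic, so its Laplacian has no atom. This Laplacian is $O(|\sigma(z)|^{-l}|z_i|^{-2a})$. We conclude, after increasing $l$, by Green's formula and the bound
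$$\int_{|\zeta|<1}|\zeta|^{-2a}|z_i-\zeta|^{-1}\,\mathbf i\,\mathrm d\zeta\wedge\mathrm d\overline\zeta\leq C|z_i|^{-a}.\qedhere$$
\end{proof}

\section{A model of the adapted cotangent bundle on a log resolution}\label{sec:model}

\subsection{The case of surfaces}

Let $(S,D)$ be a projective lc surface pair. Let $\pi:\hS\to S$ be any log resolution satisfying \eqref{extract}, and put $P:=\pi(E)$. We use Notation~\ref{notation}, and we write $\Sigma$ instead of $Y$ for the Kawamata cover.

\begin{prop}\label{model}
There is a locally free subsheaf $\cM\subset\Omega_f(B)$, equal to $\Omega_f(B)$ outside $F$, with the following properties:
\begin{itemize}
\item[$(i)$] $c_1(\cM)=g^*(K_S+D)$;
\item[$(ii)$] $c_2(\cM)=c_2(\Omega_f(B))+\frac14\deg f\sum_{x\in P}\hvol(x;S,D)$;
\item[$(iii)$] $\cM$ is semistable of degree zero on every irreducible component of $F$;
\item[$(iv)$] if $(S,D)$ is klt, the natural map $\cM\to\Omega^1_\Sigma(\log B')$ takes values in $\Omega^1_\Sigma$.
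\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1: an intermediate surface.} We factor $\pi$ as $\hS\xrightarrow{\rho}S'\xrightarrow{\mu}S$. Over a klt point of $P$, the morphism $\mu$ is that of Theorem~\ref{LiXu}. Over the other points of $P$, we take for $S'$ a minimal model of $(\hS,B)$ over $S$, which is a dlt modification. With $\Gamma:=\rho_*B$, the pair $(S',\Gamma)$ is $\Q$-factorial and dlt, and
$$K_{S'}+\Gamma=\mu^*(K_S+D)+\sum_{x\in P\text{ klt}}A_xG_x.$$
We have $\mu^{-1}(P)\subset\lfloor\Gamma\rfloor$. Indeed, exceptional curves have coefficient one, and a non-klt point at which the pair is dlt lies on a component with coefficient one. Define
$$R:=K_{\hS}+B-\rho^*(K_{S'}+\Gamma),\qquad Q:=\frac12\rho^*\sum_{x\in P\text{ klt}}A_xG_x.$$
Both divisors are effective, and $R$ is $\rho$-exceptional. We require $NB$, $NR$ and $NQ$ to be integral.

When $S$ is a general surface in $X$, one integer $N$ works for all $S$. Indeed, $Q$ depends only on the weighted graphs by Lemma~\ref{graph}, and $R+2Q$ is the restriction of $K_{\hX}+B-\pi^*(K_X+\Delta)$.

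\medskip
\textbf{Step 2: the modification.} Fix $m$ such that $m\lfloor\Gamma\rfloor$ is Cartier. For $p\in\mu^{-1}(P)$, let $t_p$ be a local equation of this divisor at $p$, and set
$$\tau_p:=\frac1m\frac{\mathrm dt_p}{t_p}.$$
Near $\rho^{-1}(p)$, this form has logarithmic poles along components of $\lfloor B\rfloor$ only. Through every point of $\rho^{-1}(p)$ passes such a component with positive residue. Hence $\tau_p$ is a nowhere vanishing section of $\Omega_f(B)$ near $(\rho f)^{-1}(p)$, and there the map
$$\tau_p\wedge\cdot:\Omega_f(B)\longrightarrow\det\Omega_f(B)=\cO\big(f^*(K_{\hS}+B)\big)$$
is surjective with trivial kernel.

Let $\cW$ be the preimage of the subsheaf $\det\Omega_f(B)\otimes\cO(-f^*R)$. This changes $\Omega_f(B)$ only over the finitely many points of $\rho(R)$, so it defines a global subsheaf $\cW\subset\Omega_f(B)$. Near every fiber $(\rho f)^{-1}(p)$ we have
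\begin{equation}\label{localext}
0\to\cO\cdot\tau_p\to\cW\to\cO\big(f^*\rho^*(K_{S'}+\Gamma)\big)\to0.
\end{equation}
In particular $\cW$ is locally free. We set
$$\cM:=\cW\otimes\cO(-f^*Q).$$

The quotient $\Omega_f(B)/\cW$ is $\det\Omega_f(B)\otimes\cO_{f^*R}$. Writing $c_i:=c_i(\Omega_f(B))$, we get
$$c(\cW)=(1+c_1+c_2)\,\frac{1+c_1-f^*R}{1+c_1}=1+(c_1-f^*R)+c_2.$$
Thus $c_1(\cW)=g^*(K_S+D)+2f^*Q$, which gives $(i)$. We also get $c_2(\cM)=c_2-(f^*Q)^2$, which gives $(ii)$ since $-Q^2=\frac14\sum\hvol(x;S,D)$. If the pair is klt, then $f^*Q\geq F$ and all other coefficients of $B$ are less than one. This proves $(iv)$.

\medskip
\textbf{Step 3: semistability.} Let $C$ be a component of $F$. By $(i)$, it remains to show that $\cW_{|C}$ is semistable. If $\rho f$ contracts $C$, then $\cW_{|C}$ is an extension of line bundles of degree zero by \eqref{localext}.

Otherwise $\rho f$ induces a finite map $q:C\to G$ onto a $\mu$-exceptional curve. The residue along $G$ is a map $\cW_{|C}\to\cO_C$. It is surjective because $\tau_p$ has residue $1$ for each $p\in G$. Its kernel is identified with $\det\cW_{|C}$ by the Poincar\'e residue. By the definition of the different, we obtain
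\begin{equation}\label{residue}
0\to\cO_C\big(q^*(K_G+\mathrm{Diff})\big)\to\cW_{|C}\to\cO_C\to0.
\end{equation}
If $G$ lies over a non-klt point, then $\deg(K_G+\mathrm{Diff})=0$ and we are done.

Assume that $G=G_x$. If $z$ is a coordinate on $G$ centered at $p$, then \eqref{residue} shows that $\tau_p$ and $z^{-\delta_p}\mathrm dz$ form a frame of $\cW_{|C}$ near $q^{-1}(p)$. Let $\cW_0$ be the bundle on $G$ with local frames $(\tau_p,\mathrm dz)$. It is the extension of $\cO_G$ by $K_G$ with cocycle $\frac1m\mathrm d\log(t_p/t_{p'})_{|G}$. Its class is a non-zero multiple of $G^2\neq0$, so
$$\cW_0\simeq\cO_{\PP^1}(-1)^{\oplus2},\qquad\cW_{|C}=q^*\cW_0+\cO_C\big(q^*(K_G+\mathrm{Diff})\big).$$
The slope of $\cW_{|C}$ is $(\delta/2-1)\deg q<0$.

Suppose that $\cW_{|C}$ is unstable. We may replace $q$ by its Galois closure. The maximal destabilizing line bundle $\cL$ is then Galois invariant, so it is the saturation of $q^*\cL_0$ for a line subbundle $\cL_0\subset\cW_0$. It is not the kernel in \eqref{residue}, which has degree $(\delta-2)\deg q$. Hence the residue $\cL_0\to\cO_G$ is non-zero. Since $\deg\cL_0\leq-1$, it vanishes at some point $p$.

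Near $p$, the bundle $\cL_0$ is therefore generated by $\mathrm dz+a\tau_p$ with $a(p)=0$. As $\delta_p<1$, the bundle $\cL$ is generated by $z^{-\delta_p}(\mathrm dz+a\tau_p)$. So the residue $\cL\to\cO_C$ vanishes on $(1-\delta_p)q^*p$, and by \eqref{Troyanov}
$$\deg\cL\leq(\delta_p-1)\deg q\leq(\delta/2-1)\deg q.$$
This is a contradiction.
\end{proof}

\subsection{Proof of Theorem C}

We may assume that $S$ is projective and that the pair is log smooth away from $x$. We choose $\pi$ with $P=\{x\}$. Let us recall Langer's definitions \cite[Def.~1.2, 1.3 and 3.1]{Lan03}. For a bundle $\cG$ on $\Sigma$, set
$$\chi(\nu,\cG):=\operatorname{length}\big((\nu_*\cG)^{\vee\vee}/\nu_*\cG\big)+\operatorname{length}R^1\nu_*\cG.$$
For $\cF$ of rank two, let $c_1(\nu,\cF)$ be the $\Q$-divisor supported on $F$ that has the same degree as $\cF$ on each component of $F$. Then
$$c_2(\nu,\cF):=\frac14c_1(\nu,\cF)^2+\frac34\liminf_{k\to\infty}\frac{\chi\big(\nu,\mathrm{Sym}^{2k}\cF\otimes(\det\cF)^{-k}\big)}{k^3},$$
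and $e_{\mathrm{orb}}(x;S,D):=-c_2(\nu,\Omega_f(B))/\deg f$.

The number $c_2(\cF)-c_2(\nu,\cF)$ depends only on $(\nu_*\cF)^{\vee\vee}$ \cite[Def.--Prop.~1.7]{Lan03}. By Proposition~\ref{model}$(ii)$, it is therefore enough to show that $c_2(\nu,\cM)=0$. We have $c_1(\nu,\cM)=0$. The bundle $\cG:=\mathrm{Sym}^{2k}\cM\otimes(\det\cM)^{-k}$ has rank $2k+1$, and it is semistable of degree zero on each component $F_i$ of $F$.

First, $\nu_*\cG$ is reflexive. Indeed, suppose that a section has polar divisor $\Lambda\neq0$ supported on $F$. Some component $F_i$ of $\Lambda$ satisfies $\Lambda\cdot F_i<0$. We get a non-zero section of $\cG(\Lambda)_{|F_i}$, which is semistable of negative degree, a contradiction.

Next, fix an effective divisor $\Lambda$ supported on $F$ with $\Lambda\cdot F_i<0$ for all $i$. The sheaf $\cO_{s\Lambda}$ has a filtration whose quotients are the line bundles $\cO_{F_i}(-j\Lambda-\Lambda')$, where $0\leq j<s$ and $(i,\Lambda')$ runs over a fixed finite list. For a line bundle $A$ on $F_i$, semistability gives
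$$h^1(F_i,\cG\otimes A)\leq\rk\cG\cdot\max\big(0,\deg K_{F_i}+1-\deg A\big).$$
The degrees of the quotients tend to infinity with $j$. By the theorem on formal functions, $R^1\nu_*\cG$ has length $O(k)$. Hence $c_2(\nu,\cM)=0$. \qed

\subsection{General surfaces in higher dimension}

We return to Notation~\ref{notation}. Let $S\subset X$ be a general surface and let $\Sigma:=g^{-1}(S)$. It is smooth, connected and transverse to $B'$. Transversality gives an exact sequence of bundles
$$0\to\cN\to\Omega_f(B)_{|\Sigma}\to\Omega_f(B_{|\hS})\to0,\qquad\cN=\bigoplus_i\cO_\Sigma(-m_iH).$$
We define $\cM_\Sigma\subset\Omega_f(B)_{|\Sigma}$ as the preimage of $\cM$. It is an extension of $\cM$ by $\cN$.

\begin{prop}\label{modeln}
The rank $n$ bundle $\cM_\Sigma$ is semistable of degree zero on every component of $F\cap\Sigma$. Its Chern classes are
$$c_1(\cM_\Sigma)=g^*(K_X+\Delta)_{|\Sigma},\qquad c_2(\cM_\Sigma)=\Big(\deg f\prod_im_i\Big)\,c_2(X,\Delta)\cdot L^{n-2}.$$
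\end{prop}

\begin{proof}
The bundle $\cN$ is trivial on the components of $F\cap\Sigma$, which gives the first claim. The formula for $c_1$ is adjunction. Since $c_1(\cN)$ is orthogonal to every divisor supported on $F\cap\Sigma$, we have
$$c_2(\cM_\Sigma)-c_2(\Omega_f(B)_{|\Sigma})=c_2(\cM)-c_2(\Omega_f(B_{|\hS})).$$
We conclude by Proposition~\ref{model}$(ii)$ and \eqref{c2}.
\end{proof}

\section{Stability of adapted bundles}\label{sec:stab}

In this section, $c_1(X,\Delta)=\lambda c_1(L)$ with $L$ ample. We assume either that $\lambda=-1$, or that the pair is klt and carries a K\"ahler--Einstein metric $\omega$. Statements involving $\omega$ refer to the klt case. Slopes are taken with respect to the nef and big class $H$, and stability is tested on subsheaves of smaller rank.

\subsection{A bundle of rank $n+1$ and its curvature}

We define a Higgs bundle $(\cE,\theta)$ on $Y$, and a metric $h$ on it over $Y^\circ$.
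\begin{itemize}
\item If $\lambda=1$, then $\cE$ is the canonical extension and $\theta=0$. Write $\omega=\ddc\phi_\alpha$ on open sets $U_\alpha$ covering $X$. We glue the bundles $\cO\oplus\cT$ over the sets $g^{-1}(U_\alpha)$ so that, for a section $(a,v)$, both $v$ and $a+\partial\phi_\alpha(v)$ are independent of $\alpha$. The gluing maps are holomorphic because $\phi_\alpha-\phi_\beta$ is pluriharmonic. We set
$$|(a,v)|_h^2:=\kappa\,|a+\partial\phi_\alpha(v)|^2+|v|^2_\omega.$$
\item If $\lambda\leq0$, then $\cE:=\cO\oplus\cT$ and $|(a,v)|_h^2:=|a|^2+|v|_\omega^2$. For a tangent vector $\xi$, we set $\theta_\xi(a,v):=(0,\sqrt{-\kappa}\,a\xi)$. This Higgs field has at most logarithmic poles, along $f^{-1}\lfloor B\rfloor$.
\end{itemize}
The slope of $\cE$ is $\kappa H^n$. By Lemma~\ref{estimate}, for any smooth metric $h_{\mathrm{sm}}$ on $\cE$ there are $C,l$ such that
\begin{equation}\label{growth}
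C^{-1}|\sigma|^lh_{\mathrm{sm}}\leq h\leq C|\sigma|^{-l}h_{\mathrm{sm}}.
\end{equation}

For a metric $k$ on a Higgs bundle, put $\bK_k:=\mathbf i\Theta(k)+\mathbf i[\theta,\theta^*]$. Let $\Rm$ be the curvature of $\omega$, and set
$$\Rm^\circ(\xi,\overline\xi)v:=\Rm(\xi,\overline\xi)v-\kappa\big(|\xi|^2v+\langle v,\xi\rangle\xi\big).$$
This tensor vanishes exactly when $\omega$ has constant holomorphic sectional curvature. In the direction $(\xi,\overline\xi)$, the second fundamental form (if $\lambda=1$) or the commutator $[\theta_\xi,\theta_\xi^*]$ (if $\lambda\leq0$) adds to $0\oplus\Rm(\xi,\overline\xi)$ the endomorphism $(a,v)\mapsto(\kappa|\xi|^2a,-\kappa\langle v,\xi\rangle\xi)$. The off-diagonal terms vanish because $\omega$ is K\"ahler. So in the orthogonal splitting $\cO\oplus\cT$ we have, as in \cite{Tia92,Sim88},
\begin{equation}\label{curvature}
\bK_h=\kappa\,\omega\otimes\id+(0\oplus\Rm^\circ),\qquad\bK_h\wedge\omega^{n-1}=\kappa\,\omega^n\otimes\id.
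\end{equation}

We will also use Bochner's formula. If $s$ is a holomorphic section with $\theta s=0$, then
\begin{equation}\label{Bochner}
\partial\overline\partial|s|_k^2(\xi,\overline\xi)=|\nabla_\xi s|^2+|\theta_\xi^*s|^2-\langle\bK_k(\xi,\overline\xi)s,s\rangle,\qquad
\ddc\log|s|_k^2\geq-\frac{\langle\bK_ks,s\rangle}{|s|_k^2}.
\end{equation}

\subsection{A Liouville theorem}

Fix a K\"ahler form $\omega_Y$ on $Y$. Let $W\subset Y^\circ$ be a dense Zariski open set.

\begin{defi}
A function $u\in\mathcal C^\infty(W)$ is \emph{moderate} if $u\leq-\psi$ for some quasi-psh function $\psi$ on $Y$ that is smooth on $W$ and bounded near the general point of every prime divisor not contained in $F$.
\end{defi}

\begin{lemm}\label{Liouville}
Let $u$ be a moderate function.
\begin{itemize}
\item[$(i)$] If $\ddc u\wedge\omega^{n-1}\geq-C(\omega_Y+\omega)\wedge\omega^{n-1}$, then $\int_W\ddc u\wedge\omega^{n-1}\leq0$.
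\item[$(ii)$] If $\ddc u\wedge\omega^{n-1}\geq0$, then $u$ is constant.
\end{itemize}
\end{lemm}

\begin{proof}
Rescale $\omega_Y$ so that $T:=\omega_Y+\ddc\psi\geq0$. The mass of a non-pluripolar product of currents with small unbounded locus depends only on their singularity types \cite[Thm.~1.16]{BEGZ10}. Since $\varphi$ is bounded, we get
$$\int_WT\wedge\omega^{n-1}=\int_WT\wedge\omega_X^{n-1}.$$
The part of $T$ carried by $Y\setminus W$ is a divisor supported on $F$, and $\omega_X^{n-1}$ vanishes on $F$. So the right-hand side equals $[\omega_Y]\cdot H^{n-1}$, and $\int_W\ddc\psi\wedge\omega^{n-1}=0$. Replacing $u$ by $u+\psi$, we may assume in $(i)$ that $u\leq0$.

Let $\varrho$ be an $\omega_Y$-psh function that is smooth on $W$ and tends to $-\infty$ along $Y\setminus W$. Let $\vartheta$ be a smooth convex function with $\vartheta=0$ on $(-\infty,-1]$ and $\vartheta'=1$ on $[0,\infty)$. The function $\vartheta(u+\varepsilon\varrho+j)$ has compact support in $W$. Stokes' theorem and convexity give
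$$\int_W\vartheta'(u+\varepsilon\varrho+j)\,\ddc u\wedge\omega^{n-1}\leq\varepsilon\,[\omega_Y]\cdot H^{n-1}.$$
The negative part of $\ddc u\wedge\omega^{n-1}$ is integrable. We obtain $(i)$ by letting $j\to\infty$ and then $\varepsilon\to0$.

For $(ii)$, apply $(i)$ to the moderate function $\log(1+e^u)$. Its Laplacian is at least $e^u(1+e^u)^{-2}|\partial u|^2$, so $\partial u=0$.
\end{proof}

\subsection{Polystability and restriction to surfaces}

For log Fano pairs with standard coefficients, the next statement is contained in \cite[Thm.~A]{Dai26}. Semistability for general K-semistable log Fano pairs appears in \cite[Thm.~5.8]{XZG26}.

\begin{prop}\label{polystable}
If $\lambda\geq0$, then $\cE$ is semistable. Moreover, there are stable saturated subsheaves $\cE_j\subset\cE$ of slope $\kappa H^n$ such that $\cE=\bigoplus\cE_j$ over $Y\setminus F$.
\end{prop}

\begin{proof}
Let $\cF\subset\cE$ be saturated of rank $s$, and let $W\subset Y^\circ$ be the locus where it is a subbundle. Choose a smooth metric on $\det\cF$, with curvature $\gamma$. Let $u$ be the logarithm of the squared norm of the map $\det\cF\to\bigwedge^s(\cE,h)$. It is moderate by \eqref{growth}. If $\beta$ is the suitably normalized second fundamental form, then \eqref{curvature} gives
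$$\ddc u\wedge\omega^{n-1}=\gamma\wedge\omega^{n-1}-s\kappa\,\omega^n+|\beta|^2\omega^n.$$
By Lemma~\ref{Liouville},
$$c_1(\cF)\cdot H^{n-1}+\int_W|\beta|^2\omega^n\leq s\kappa H^n.$$
This proves semistability. If $\cF$ has slope $\kappa H^n$, then $\beta=0$, so the orthogonal projection onto $\cF$ is holomorphic on $W$. By \eqref{growth}, it extends to a meromorphic endomorphism of $\cE$ with poles only along $F$. The decomposition follows by induction on the rank.
\end{proof}

Let $\Sigma$ be the preimage of a general surface $S$. Near the fiber over each point of $S\cap\pi(E)$, we have a splitting $\cE=\cO\oplus\cT$. Replacing $\cT_{|\Sigma}$ by $\cM_\Sigma^\vee$ there, we obtain a Higgs bundle
$$0\to\cO_\Sigma\to\cE_\Sigma\to\cM_\Sigma^\vee\to0$$
that agrees with $\cE_{|\Sigma}$ outside $F$. Its Higgs field has at most logarithmic poles, and it has no pole in the klt case by Proposition~\ref{model}$(iv)$. For a sheaf of rank $s$, put $\disc:=2sc_2-(s-1)c_1^2$. By Proposition~\ref{modeln},
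\begin{equation}\label{disc}
c_1(\cE_\Sigma)=(n+1)\kappa H,\qquad\disc(\cE_\Sigma)=\Big(\deg f\prod_im_i\Big)\,\MY_L(X,\Delta).
\end{equation}

For $\ell=(\ell_1,\dots,\ell_{n-1})\in\prod_{i=1}^{n-1}|m_iL|$, set $C_\ell:=g^{-1}(\bigcap_j\ell_j)$ and $\Sigma_{\ell,i}:=g^{-1}(\bigcap_{j\neq i}\ell_j)$.

\begin{lemm}\label{restriction}
One can choose the $m_i$, with each $\frac12m_iL$ very ample, and a dense Zariski open set $\cU\subset\prod|m_iL|$ such that the following holds for all $\ell\in\cU$. Each $\Sigma=\Sigma_{\ell,i}$ is the preimage of a general surface. The curve $C_\ell$ is smooth, connected and disjoint from $F$. Moreover:
\begin{itemize}
\item[$(i)$] if $\lambda\geq0$, the bundles $\cE_{j|C_\ell}$ are stable, $\cE_\Sigma$ is semistable, and the $\cE_j$ define stable subsheaves of $\cE_\Sigma$ of the same slope;
\item[$(ii)$] if $\lambda=-1$, the Higgs bundles $\cE_{|C_\ell}$ and $\cE_\Sigma$ are stable.
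\end{itemize}
\end{lemm}

\begin{proof}
We use Langer's restriction theorem for nef polarizations \cite[Thm.~5.2]{Lan04}. If $m$ is large, an $H$-stable torsion free sheaf remains stable on every normal member of $|mH|$ on which it is torsion free. We apply it $n-1$ times and use the openness of stability on curves. It follows that, for suitable $m_i$, finitely many given stable sheaves are stable on the general curve $C_\ell$. Slopes on $\Sigma_{\ell,i}$ can be computed on the curves obtained by moving $\ell_i$. This proves $(i)$.

If $\lambda=-1$, the orbifold tangent sheaf of $(X,\Delta)$ is semistable with respect to $L$ \cite[Thm.~C]{GT22}. Semistability is invariant under finite covers and slopes ignore $F$, so $\cT$ is semistable. Applying the above to its Jordan--H\"older quotients, we find that $\Omega_f(B)_{|C_\ell}$ and $\cM_\Sigma$ are semistable. Let $\cG$ be either of them, and let $\mu>0$ be its slope.

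The dual Higgs bundle is $\cO\oplus\cG$. The kernel of the Higgs field on $\cG$ is the conormal subbundle, a sum of line bundles $\cO(-m_jH)$. Let $\cF$ be a non-zero invariant subsheaf of smaller rank, and let $\cF_1$ be its projection to $\cG$. If $\cF\cap\cO=0$, then $\cF\simeq\cF_1$ lies in that kernel and has negative slope. Otherwise $s:=\rk\cF_1<n$, and the slope of $\cF$ is at most $\frac{s}{s+1}\mu<\frac{n}{n+1}\mu$. This proves $(ii)$.
\end{proof}

\section{Proof of Theorem A}

On a smooth projective surface, a Higgs bundle that is stable for an ample class satisfies $\disc\geq0$. This is \cite[Prop.~3.4]{Sim88}, and \cite[Thm.~6.5]{Moc06} if the Higgs field has logarithmic poles along a simple normal crossing divisor. If there is no pole and $\disc=0$, the bundle has a metric whose curvature $\bK$ is scalar \cite[Thm.~1 and Prop.~3.4]{Sim88}. We need the following standard variant.

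\begin{lemm}\label{BG}
Let $\cV$ be a logarithmic Higgs bundle on a smooth projective surface, semistable for a nef and big $\Q$-divisor $H$. Then $\disc(\cV)\geq0$. If equality holds, every Jordan--H\"older quotient $\cQ_i$ is locally free and stable for an ample class, and it satisfies $\disc(\cQ_i)=0$ and $c_1(\cQ_i)/\rk\cQ_i\equiv c_1(\cV)/\rk\cV$.
\end{lemm}

\begin{proof}
Let $A$ be ample. The $H$-slopes of the subsheaves of $\cQ_i^{\vee\vee}$ form a discrete set, and their $A$-slopes are bounded above. So $\cQ_i^{\vee\vee}$ is $(H+\varepsilon A)$-stable for small $\varepsilon>0$, and $\disc(\cQ_i)\geq\disc(\cQ_i^{\vee\vee})\geq0$. The first inequality is strict unless $\cQ_i$ is locally free. With $s_i:=\rk\cQ_i$, $s:=\rk\cV$ and $\alpha_i:=c_1(\cQ_i)/s_i$, we have
$$\frac{\disc(\cV)}s=\sum_i\frac{\disc(\cQ_i)}{s_i}-\frac1s\sum_{i<j}s_is_j(\alpha_i-\alpha_j)^2.$$
Since $(\alpha_i-\alpha_j)\cdot H=0$ and $H^2>0$, the Hodge index theorem concludes the proof.
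\end{proof}

Lemmas~\ref{restriction} and~\ref{BG} and formula \eqref{disc} give $\MY_L(X,\Delta)\geq0$ for lc pairs with $L=K_X+\Delta$ ample, and for K\"ahler--Einstein klt pairs.

The remaining cases follow by perturbation. Let $A$ be a general member of a very ample linear system. Then $(X,\Delta+A)$ is lc, $\pi$ is a log resolution of it, and $A$ contains no component of $\pi(E)$. By \eqref{c2}, the class $c_2(X,\Delta+\varepsilon A)$ is continuous in $\varepsilon\geq0$.
\begin{itemize}
\item If $K_X+\Delta$ is nef, we apply the inequality to $(X,\Delta+\varepsilon A)$ and let $\varepsilon\to0$.
\item If $K_X+\Delta\equiv0$, we do the same with $A\in|mL|$, dividing by $\varepsilon^{n-2}$ before taking the limit.
\item If $(X,\Delta)$ is a K-semistable log Fano pair, we take $A\in|mL|$ with $m\geq2$, and we set $\Delta_\varepsilon:=\Delta+\frac\varepsilon mA$. Since $(X,\Delta+A)$ is lc, log discrepancies are multiplied by at least $1-\varepsilon/m$. The anticanonical class is multiplied by $1-\varepsilon$. So the stability threshold of $(X,\Delta_\varepsilon)$ is at least $\frac{1-\varepsilon/m}{1-\varepsilon}>1$, and this pair is K\"ahler--Einstein by \cite{LTW22}. We let $\varepsilon\to0$. \qed
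\end{itemize}

\section{Proof of Theorem B}

From now on the pair is klt and K\"ahler--Einstein. We will use several times the theorem of Grauert and Remmert \cite{GR56}: on a normal complex space, a psh function extends across an analytic subset of codimension at least two. In particular, it is locally bounded above near that subset.

\subsection{Equality implies constant curvature}

Assume that $\MY_L(X,\Delta)=0$. By the \emph{summands} of $\cE$ we mean the $\cE_j$ if $\lambda\geq0$, and the Higgs bundle $\cE$ itself if $\lambda=-1$.

\subsubsection{Metrics on surfaces and curves}

Let $\ell\in\cU$ and $\Sigma=\Sigma_{\ell,i}$. By \eqref{disc} and Lemma~\ref{BG}, every Jordan--H\"older quotient $\cQ$ of $\cE_\Sigma$ has a metric whose curvature $\bK$ is scalar, and $c_1(\cQ)/\rk\cQ\equiv\kappa H$. After a conformal change given by the $\ddc$-lemma, this metric satisfies
\begin{equation}\label{flat}
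\bK=\kappa\,\omega_X\otimes\id.
\end{equation}
Each summand maps non-trivially to some $\cQ$. Both are stable of the same slope, so the map is generically an isomorphism and its determinant vanishes only on curves of $H$-degree zero. It is therefore an isomorphism outside $F$. Taking the orthogonal sum, we get a solution $k_\Sigma$ of \eqref{flat} on $\cE_{|\Sigma\setminus F}$.

Fix a point $y_0\in Y^\circ$ lying on some curve $C_\ell$ with $\ell\in\cU$, and put $x_0:=g(y_0)$. Let $\cU_0\subset\cU$ be the set of tuples passing through $x_0$. For $\ell\in\cU_0$, there is a unique solution $k_\ell$ of \eqref{flat} on $\cE_{|C_\ell}$ for which the summands are orthogonal and have the same determinant metrics at $y_0$ as for $h$. Indeed, on a stable Higgs bundle a solution is unique up to a constant.

Stability also shows that the kernel of the linearized equation on each summand consists of the constants. By the implicit function theorem, $k_\ell$ depends smoothly on $\ell$. If $\lambda=-1$, the automorphism $(a,v)\mapsto(-a,v)$ changes $\theta$ into $-\theta$ and preserves \eqref{flat}. By uniqueness, $\cO$ and $\cT$ are then $k_\ell$-orthogonal.

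\subsubsection{Gluing}

Let $X^*$ be the union of the sets $g(C_\ell)\setminus\{x_0\}$ for $\ell\in\cU_0$, and let $Y^*:=g^{-1}(X^*)$. The pairs $(\ell,x)$ such that $\ell$ passes through $x_0$ and $x\neq x_0$ form a fiber bundle over $X\setminus\{x_0\}$, whose fiber is a product of projective spaces. Hence $X^*$ is Zariski open.

The members of $|m_iL|$ through $x_0$ form a very ample system on the blow-up of $x_0$. It follows that every prime divisor meets $X^*$. Thus $Y^*$ is an open subset of $\overline Y$ whose complement has codimension at least two. It also follows that, at each point of $Y^*\cap Y^\circ$, the tangent lines of the curves $C_\ell$ with $\ell\in\cU_0$ are dense among all directions.

Fix $y\in Y^*$. The tuples $\ell\in\cU_0$ with $y\in C_\ell$ form a connected open subset of a product of projective spaces. If two of them, $\ell$ and $\ell'$, differ only in the $i$-th entry, then both curves lie on $\Sigma=\Sigma_{\ell,i}$. By uniqueness, $k_\ell$ and $k_{\ell'}$ are the restrictions of $k_\Sigma$, normalized at $y_0$. So $k_\ell(y)$ is constant in each entry of $\ell$, and therefore independent of $\ell$.

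This defines a metric $k$ on $\cE_{|Y^*}$. It is smooth, because the universal curve maps submersively to $Y^*$. The $(1,1)$-form $\bK_k-\kappa\omega_X\otimes\id$ vanishes on a dense set of complex tangent lines, so $k$ satisfies \eqref{flat}.

\subsubsection{Comparison with the K\"ahler--Einstein metric}

The bundle $\ker\theta$ is $\cE$ if $\lambda\geq0$ and $\cT$ if $\lambda=-1$. Since $H$ is the pullback of an ample class on $\overline Y$, there are finitely many sections $s$ of some $\ker\theta\otimes\cO(mH)$ that generate it outside $F$. By \eqref{Bochner}, the functions $\log|s|_k^2$ are $C\omega_X$-psh on $Y^*$, hence bounded above. Therefore $k\leq C|\sigma|^{-l}h_{\mathrm{sm}}$ on $\ker\theta$.

If $\lambda=-1$, we must also bound $k$ on the orthogonal factor $\cO$. By \eqref{flat}, the function $\psi:=-\log|(1,0)|_k^2$ satisfies $\ddc\psi\geq\kappa\omega_X$ on $Y^*$. It extends to a quasi-psh function on $\overline Y$, which we pull back to $Y$. Setting $\psi:=0$ if $\lambda\geq0$, we obtain in all cases
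$$k\leq Ce^{-\psi}|\sigma|^{-l}h_{\mathrm{sm}}.$$

On $W:=Y^*\cap Y^\circ$, the metric $h_0:=e^{-\kappa\varphi}k$ satisfies $\bK_{h_0}=\kappa\,\omega\otimes\id$. By \eqref{curvature}, the Higgs bundle $\mathcal Hom((\cE,h),(\cE,h_0))$ satisfies $\bK\wedge\omega^{n-1}=0$. Its section $\id$ is holomorphic and is killed by the Higgs field. So $u:=\log|\id|^2$ satisfies $\ddc u\wedge\omega^{n-1}\geq0$, and it is moderate by \eqref{growth} and the bound on $k$.

By Lemma~\ref{Liouville}, the function $u$ is constant. Formula \eqref{Bochner} then shows that $h$ and $h_0$ have the same Chern connection and define the same adjoint $\theta^*$. Thus $\bK_h=\bK_{h_0}$, and $\Rm^\circ=0$ by \eqref{curvature}. This proves $(i)\Rightarrow(ii)$.

\subsection{The developing map on a log resolution}

Assume $(ii)$. Let $\MM_\kappa$ be the ball, $\C^n$ or $\PP^n$, according to the sign of $\kappa$. Each point $o\in\MM_\kappa$ is the center of affine coordinates $w$, unique up to $U(n)$, in which the metric is $\ddc\Phi_\kappa(|w|^2)$.

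Let $V\subset\hX$ be a small polydisc centered at a point $p$, with $V^\circ:=V\setminus|B|=\{z_1\cdots z_s\neq0\}$. On $V$ we have $\omega=\ddc\phi$ with $\phi$ bounded and psh. The developing map $\dev$ from the universal cover of $V^\circ$ to $\MM_\kappa$ is a holomorphic local isometry, equivariant under $\pi_1(V^\circ)=\mathbb Z^s$.

We say that a multivalued function is \emph{of monomial type} if it equals $z^\alpha u$, with $\alpha\in[0,1)^s$ and $u\in\cO(V)$. A bounded holomorphic function on which $\mathbb Z^s$ acts by a unitary character is of monomial type.

\begin{lemm}\label{normalform}
After shrinking $V$, there are a point $o_p\in\MM_\kappa$ and affine coordinates centered at $o_p$ in which the components $w_j$ of $\dev$ are of monomial type and tend to $0$ at $p$.
\end{lemm}

\begin{proof}
It suffices to show that $\dev$ has a limit $o_p$ as $z\to0$, uniformly on the universal cover. This limit is then fixed by the monodromy. In coordinates centered at $o_p$, the map $\dev$ is bounded near $p$, and the monodromy is unitary and can be diagonalized.

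\emph{Case $\kappa>0$.} Lift $\dev$ to a holomorphic map $\Xi$ with values in $\C^{n+1}$ such that $|\Xi|^2=e^{\kappa\phi}$. The monodromy acts on $\Xi$ by unitary matrices, which commute because the values of $\Xi$ span $\C^{n+1}$. In a basis of eigenvectors, the components of $\Xi$ are of monomial type. So $\Xi$ has a limit at $p$, which is non-zero because $\phi$ is bounded below.

\emph{Case $\kappa=0$.} We treat any holomorphic map $w$ to some $\C^m$ that is equivariant under isometries and such that $\ddc|w|^2$ has locally finite mass on $V$. Diagonalize the linear part of the monodromy. On a coordinate with non-trivial character, the translation part is a coboundary since the group is abelian, and we remove it. Each component is then of the form
$$z^\alpha u\qquad\text{or}\qquad u+\sum_ic_i\log z_i,\qquad\text{with }u\in\cO(V^\circ).$$
Its partial derivatives are locally square integrable on $V$. Expand them in Laurent series. By orthogonality of the monomials, all $c_i$ vanish and no negative exponent occurs. So the components are of monomial type.

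\emph{Case $\kappa<0$.} By the Schwarz--Pick lemma, the $s$ generators of the monodromy have translation length zero. If they are all elliptic, they have a common fixed point since they commute. In suitable coordinates centered there, the components of $\dev$ are of monomial type, and we are done.

Suppose that one generator is parabolic. Its fixed point at infinity is fixed by all the generators. In the corresponding Siegel model, $\tau:=\operatorname{Re}w_0-|w'|^2>0$ is invariant, the monodromy acts on $w'\in\C^{n-1}$ by isometries, and $\omega=\kappa^{-1}\ddc\log\tau$ on $V^\circ$.

The negative psh function $-\tau$ extends to $V$, and so does $-\log\tau$. The latter has zero Lelong numbers, since $\log\tau\leq\varepsilon\tau+C_\varepsilon$ for all $\varepsilon>0$. Hence $\kappa^{-1}\log\tau-\phi$ is pluriharmonic on $V$, and $\tau$ is locally bounded.

The form $\ddc|w'|^2=-\ddc\tau$ has locally finite mass. By the previous case, we may assume after a Heisenberg translation and a rotation that the components of $w'$ are of monomial type. Each generator then acts by $(w_0,w')\mapsto(w_0+\mathbf ic,Aw')$, with $c\in\R$ and $A$ unitary. The function $\operatorname{Re}w_0=\tau+|w'|^2$ is single-valued, pluriharmonic and locally bounded, so it extends to $V$. Thus $w_0$ is single-valued and $c=0$. Every generator is then elliptic, a contradiction.
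\end{proof}

\subsection{The cone structure}\label{sec:cone}

For arrangements, cone structures of this kind are established in \cite{Thu98,CHL05,dBP21}. Fix $x\in X$ and a bounded psh potential $\phi$ of $\omega$ near $x$.

\subsubsection{The radius}

For $p\in\pi^{-1}(x)$, Lemma~\ref{normalform} gives a continuous single-valued function $r_p:=|w|$ near $p$. The function $\Phi_\kappa(r_p^2)-\phi\circ\pi$ is bounded, and pluriharmonic off $B$. So it is pluriharmonic near $p$. Its restriction to $\pi^{-1}(x)$ has a minimum at $p$, hence is constant near $p$.

Thus $r_p(p')=0$ for $p'\in\pi^{-1}(x)$ close to $p$. This means that $o_p$ is also the limit of $\dev$ at $p'$, so $r_{p'}=r_p$ near $p'$. Since $\pi^{-1}(x)$ is compact, the germs $r_p$ come from one function $r$ on $\pi^{-1}(U)$, for some neighborhood $U$ of $x$.

The pluriharmonic function $\Phi_\kappa(r^2)-\phi\circ\pi$ is constant on the fibers of $\pi$. So $r$ descends to a continuous function on $U$, with $r(x)=0$ and $\omega=\ddc\Phi_\kappa(r^2)$. On $U^\circ:=U\cap X^\circ$, the form $\omega_0:=\ddc r^2$ is a flat K\"ahler metric, quasi-isometric to $\omega$ after shrinking $U$. The Euler field $\xi:=\sum w_j\partial/\partial w_j$ is well defined, being the $(1,0)$-gradient of $r^2$.

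\subsubsection{The Euler field}

Let $\zeta$ be a local holomorphic function on $U$. The function $|\mathrm d\zeta|^2_{\omega_0}=\sum|\partial\zeta/\partial w_j|^2$ is psh on $U^\circ$. By Lemma~\ref{estimate}, it is locally bounded away from $\pi(E)$. By the Grauert--Remmert theorem, it is locally bounded everywhere. We deduce that, locally on $U$,
\begin{equation}\label{lower}
\omega_0\geq C^{-1}\omega_X\qquad\text{and}\qquad|\xi\zeta|\leq Cr.
\end{equation}

By normality, $\xi$ extends to a holomorphic vector field on $U$. At a general point of $\Delta_i=\{z_1=0\}$, Lemma~\ref{estimate} gives $|\xi z_1|\leq C|z_1|^{a_i}$, so $\xi$ is tangent to $\Delta_i$. Its local flow therefore preserves $U^\circ$, and $r\circ\exp(t\xi)=|e^t|\,r$. Together with \eqref{lower}, this shows that $\{r=0\}$ is the zero set of $\xi$, which is analytic.

Let $\zeta=(\zeta_j)$ be a local embedding at $x$. By \eqref{lower}, the continuous function $r^2-c|\zeta|^2$ is psh near $\pi^{-1}(x)$ for some $c>0$. If $\{r=0\}$ had positive dimension at $x$, there would be a disc in $\hX$ on which $r=0$ and $\zeta$ is non-constant. Then $-|\zeta|^2$ would be subharmonic on it, which is impossible. So $x$ is an isolated zero of $r$.

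We may now take for $U$ the component of $\{r<\varepsilon\}$ containing $x$, with $\varepsilon$ so small that it is relatively compact in the previous neighborhood. The flow $\exp(t\xi)$ is then defined on $U$ for $\operatorname{Re}t\leq0$ and contracts $U$ to $x$. It identifies $(U^\circ,\omega_0)$ with a truncated Riemannian cone of radius $r$.

By H.~Cartan's theorems, the automorphisms $\exp(\mathbf it\xi)$, $t\in\R$, are dense in a compact torus that acts linearly in a suitable embedding of the germ at $x$. In this embedding $\xi$ is diagonal, and its weights are positive because the flow contracts. A nearby rational vector in the Lie algebra of the torus makes $(X,\Delta,x)$ weighted homogeneous. This proves $(b)$.

\subsubsection{The completion}

By Lemma~\ref{normalform}, near each point of $\hX$ we have $\omega\leq C\sum|z_i|^{2\alpha-2}\,\mathbf i\,\mathrm dz_i\wedge\mathrm d\overline z_i$ for some $\alpha>0$. So small sets $V^\circ$ have finite diameter. Finitely many of them cover $U^\circ\cap\{r\leq\varepsilon/2\}$, and $U^\circ$ is connected since $X$ is normal. Hence this set has finite diameter in $U^\circ$.

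By scaling, $U^\circ\cap\{r<t\}$ has diameter $O(t)$. Thus every sequence in $X^\circ$ that converges in $X$ is Cauchy for $\omega$, and two sequences with the same limit are equivalent. Conversely, by \eqref{lower}, the identity of $X^\circ$ extends to a continuous map from the completion to $X$. The diameter bound shows that this map is bijective with continuous inverse. This proves $(a)$.

\subsubsection{The cone angles}

Let $x$ be a general point of $\Delta_i=\{z_1=0\}$, and write $w_j=z_1^{\alpha_j}u_j$. By Lemma~\ref{estimate}, each $w_j$ with $\alpha_j>0$ vanishes along $\Delta_i$ to order at least $1-a_i$, and the Jacobian of $w$ has modulus comparable to $|z_1|^{-a_i}$.

Let $e$ be the number of non-zero exponents. The Jacobian is bounded if $e=0$, and it is $O(|z_1|^{e(1-a_i)-1})$ otherwise. Hence $e=1$, and the non-zero exponent, say $\alpha_1$, equals $1-a_i$. Moreover $u_1\det(\partial w_j/\partial z_k)_{j,k\geq2}$ does not vanish at $x$. So $(z_1u_1^{1/(1-a_i)},w_2,\dots,w_n)$ are coordinates as in $(c)$.

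\subsection{Constant curvature implies equality}

We still assume $(ii)$. Let $\Sigma$ be the preimage of a general surface $S$. We show that the metric induced by $\omega$ on $\cM_\Sigma$ over $\Sigma\setminus B'$ extends smoothly to $\Sigma$.

Fix $x\in S$, and take $U$ and $\omega_0$ as in Section~\ref{sec:cone}. We may assume that $S\cap U\cap\pi(E)\subset\{x\}$. Let $F_i$ be the components of $F\cap\Sigma$ over $x$, if there are any. Let $\cV$ be $\cM_\Sigma$ or its dual, with the flat metric induced by $\omega_0$ outside $B'$.

Near a point of $\Sigma\cap g^{-1}(U)$, choose coordinates $z$ adapted to $B'$ and diagonalize the local monodromy. We get
\begin{equation}\label{flatnorm}
|v|^2=\sum_{j=1}^n|z^{\alpha_j}\eta_j(v)|^2\qquad(v\in\cV),
\end{equation}
where $\alpha_j\in[0,1)^2$ and the $\eta_j$ are sections of $\cV^\vee$, holomorphic outside $B'$. By Lemma~\ref{estimate}, the $\eta_j$ are meromorphic and the norm is locally bounded outside $F$.

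Let $p_i\in\R$ be the exact order of the pole of this norm along $F_i$, and set $\Lambda:=\sum p_iF_i$. If $z_i$ is a local equation of $F_i$, then $\prod|z_i|^{2p_i}|v|^2$ is a sum of squared moduli of functions of monomial type on the total space of $\cV$. Its logarithm is psh and is not identically $-\infty$ over any $F_i$. Hence the class $\cO(1)+\Lambda$ is pseudo-effective on the bundle of lines in $\cV_{|F_i}$.

By Proposition~\ref{modeln}, the bundle $\cV_{|F_i}$ is semistable of degree zero. So $\cO(1)$ is nef and $\cO(1)^n=0$. Therefore
$$\Lambda\cdot F_i=(\cO(1)+\Lambda)\cdot\cO(1)^{n-1}\geq0\qquad\text{for all }i.$$
The negativity lemma gives $\Lambda\leq0$. Thus the flat metric is locally bounded, both on $\cM_\Sigma$ and on its dual.

It follows that the $\eta_j$ in \eqref{flatnorm} are holomorphic and that $z^{\sum\alpha_j}\eta_1\wedge\dots\wedge\eta_n$ is bounded away from zero. So all $\alpha_j$ vanish and the $\eta_j$ form a frame. In other words, the local monodromy on $\Sigma$ is trivial, and the flat frame $(\mathrm dw_j)$ extends to a holomorphic frame of $\cM_\Sigma$.

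The monodromy of $w$ is linear, so it is the same as that of $(\mathrm dw_j)$. Hence $w$ is locally single-valued on $\Sigma$, and it extends holomorphically because it is bounded. We conclude that $\cM_\Sigma$, with the metric induced by $\omega$, is locally the pullback of the hermitian bundle $\Omega^1_{\MM_\kappa}$ by a holomorphic map.

The Chern forms of $\MM_\kappa$ satisfy $2(n+1)c_2-nc_1^2=0$ pointwise. Integrating over $\Sigma$ and using Proposition~\ref{modeln}, we get $\MY_L(X,\Delta)=0$. \qed

\end{document}
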